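\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\law}{\operatorname{law}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Computing the Diameter of a Point Set in Four Dimensions\\ in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for every fixed $\eps>0$, the exact diameter of $n$ points in $\R^4$ can be computed deterministically in $O(n^{1+\eps})$ time on the real RAM. The best previous bound, roughly $n^{4/3}$, dates from 1992. No assumption is made on general position, spread or precision. In five dimensions the problem is as hard as Hopcroft's problem, so four is the largest dimension for which such a bound is possible without a near-linear algorithm for that problem.
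\end{abstract}

\section{Introduction}

The diameter of a set of $n$ points in $\R^d$ is the largest distance between two of them. It can be computed in $O(n\log n)$ time in the plane \cite{Tou83} and, after a long effort, also in three dimensions \cite{CS89,Ram01}. In four dimensions the best bound has been roughly $n^{4/3}$ since 1992 \cite{AMS92}. The geometry also changes in this dimension: points on two short arcs of orthogonal circles can form $n^2/4$ diametrical pairs.

Har-Peled \cite{HP01} proposed a simple approach. One keeps pairs of cells of a decomposition, bounds from above the distances within each pair, discards the pairs that are too short, and refines the rest. This is very fast on real inputs, but quadratic in the worst case. His paper closes by asking for substantially faster approximation algorithms in dimensions $d>3$.

We show that in four dimensions approximation is not needed to get near-linear time. For every fixed $\eps>0$, a variant of this approach computes the \emph{exact} diameter deterministically in $O(n^{1+\eps})$ time (Theorem~\ref{thm:main}).

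The algorithm splits the input into a constant number of cells and discards the short pairs of cells. It does not recurse on the surviving pairs one by one. Instead, it groups them into subproblems in the cheapest possible way. The work is in proving that a cheap grouping always exists. If it did not, there would be a probability distribution on nearly diametrical pairs in which every point has many, well spread, partners. Convexity forces the partners of a point to bend away from the great circles of the sphere around it. This lets us write the distance condition as a sum of two functions, each with few sign changes, and an entropy argument shows that no such distribution exists.

Section~\ref{sec:prelim} fixes notation and reviews earlier work. Section~\ref{sec:alg} describes the algorithm, and Section~\ref{sec:analysis} analyzes it. Section~\ref{sec:concl} discusses five dimensions and open problems.

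\section{Preliminaries}\label{sec:prelim}

For finite $P,Q\subset\R^4$, let $\Delta(P,Q)=\max_{p\in P,q\in Q}|p-q|$. The diameter of $P$ is $\Delta(P,P)$. We fix $\eps\le1/2$ with $1/\eps$ an integer, and put
\[
\varphi(u,v)=uv^\eps+u^\eps v .
\]
Note that $\varphi(uu',vv')\le\varphi(u,v)\varphi(u',v')$.

A semialgebraic set has \emph{complexity} at most $b$ if it is a Boolean combination of sign conditions on at most $b$ polynomials of degree at most $b$. The complexity of a function is that of its graph. We use quantifier elimination \cite{BPR06} in two ways. A set defined by a fixed first-order formula from sets of bounded complexity has bounded complexity. A fixed first-order statement about $O(1)$ real numbers can be decided in $O(1)$ time.

We identify $x\in\R^4$ with its lift $(x,|x|^2)\in\R^5$. For $\xi,\zeta\in\R^5$, let
\[
S(\xi,\zeta)=1-\xi_5-\zeta_5+2\sum_{i\le4}\xi_i\zeta_i .
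\]
This function is affine in each argument, and $S(x,y)=1-|x-y|^2$ for $x,y\in\R^4$.

\subsection{Partitions}

The \emph{cells} of a family of polynomials are the classes of points with the same vector of signs. A polynomial \emph{crosses} a set if its sign is not constant on the set.

\begin{lemma}\label{lem:part}
Fix $d$ and $j$. Given $n$ points in $\R^d$, one can compute deterministically, in $O(n)$ time, $O_d(j)$ affine functions with the following properties. The cells that contain input points are bounded. The cells crossed by any affine function contain $O_d(n/j^{1/d})$ input points in total.
\end{lemma}

\begin{proof}
Matou\v{s}ek's partition theorem \cite{Mat92} splits the points, in linear time, into $O(j)$ classes of size $O(n/j)$. Each class is enclosed in a relatively open simplex, and any hyperplane crosses $O(j^{1-1/d})$ of the simplices. Take affine functions that define these simplices and a bounding box. The cell of a point is then contained in its simplex. If $n\le2j$, isolate every point instead.
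\end{proof}

Apply the lemma after mapping each point of $P\subset\R^4$ to its vector of monomials of degree at most $r$. We get $O_r(1)$ polynomials of degree at most $r$, such that the cells crossed by any polynomial of degree at most $r$ contain at most $|P|/r$ points. We call their cells that meet $P$ an \emph{$r$-partition} of $P$.

The next lemma is a form of the density theorem of Alon et al.\ \cite{APPRS05}.

\begin{lemma}\label{lem:density}
Let $\mu',\nu'$ be probability distributions on finite sets $P,Q\subset\R^4$ with $S\ge0$ on $P\times Q$. There is a set $\sigma\subset\R^4$ of complexity $O(1)$ such that $T=\{y: S(x,y)\ge0\text{ for all }x\in\sigma\}$ satisfies $\mu'(\sigma)\nu'(T)\ge c_0$, for an absolute constant $c_0>0$.
\end{lemma}

\begin{proof}
Up to a factor of two, $\mu'$ is uniform on a multiset. Lift this multiset to $\R^5$, and make the copies distinct using a sixth coordinate. Apply Lemma~\ref{lem:part} with a large constant $j$. For a random copy $p$ and an independent $q\sim\nu'$, with probability at least $1/2$ the function $S(\cdot,q)$ does not cross the cell of $p$. It is then nonnegative on that cell. There are $O(1)$ cells, so one of them accounts for a constant probability. Let $\sigma$ consist of the points whose lifts lie in its projection to $\R^5$.
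\end{proof}

\subsection{Review of known algorithms and techniques}

\paragraph{Range searching.}
Lifting turns the diameter problem in $\R^4$ into halfspace range searching in $\R^5$. This gives $O(n^{4/3+\eps})$ time \cite{AMS92}, and Chan and Zheng \cite{CZ24} solve the lifted problem in $O(n^{4/3})$ time. The general lifted problem is at least as hard as Hopcroft's problem of detecting a point--line incidence \cite{Eri95}. A near-linear algorithm therefore has to use more than the lifting, unless Hopcroft's problem has one too.

\paragraph{Approximation.}
A $(1-\delta)$-approximation to the diameter in $\R^d$ can be computed in roughly $n+\delta^{-d/2}$ time \cite{AFM17,Cha18}. For $d=4$ the bound of \cite{AFM17} is $O(n\log(1/\delta)+\delta^{-3/2-\eps})$.

\paragraph{Closest pairs in three dimensions.}
The closest earlier work is the recent $O(n\operatorname{polylog}n)$ algorithm of Cheng, Mo and Ding \cite{CMD26} for bichromatic closest pairs and minimum spanning trees in $\R^3$. Their problem is the limiting case of ours in which the points lie near opposite poles of a huge $3$-sphere. Like them, we subdivide two linear orders at independent scales and study nearly tight pairs. Their key geometric lemma uses that the directions orthogonal to a pair form a plane, which fails in $\R^4$. We do not use their results.

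\paragraph{Borrowed techniques.}
Lemma~\ref{lem:lambda} is a discrete version of Frostman's lemma. Lemma~\ref{lem:entropy} uses the chain rule for entropy as in correlation rounding \cite{RT12}, and is similar in spirit to the product lemma of Einsiedler and Katok \cite{EK03}. Limit measures on real closed fields appear in \cite{CS18}. Rapidly changing subsequences are extracted by Ramsey's theorem as in \cite{BM14}.

\section{The Algorithm}\label{sec:alg}

Take $r$-partitions of $P$ and $Q$. For a cell $\sigma$ of the first and a cell $\tau$ of the second, let
\[
M(\sigma,\tau)=\sup\{|x-y|^2: x\in\sigma,\ y\in\tau\}.
\]
This plays the role of the upper bound $M(u,v)$ in \cite{HP01}.

A \emph{subproblem} is a pair $(A,B)$, where $A$ is the part of $P$ in some nonempty union of cells, and $B$ is the part of $Q$ in some nonempty union of cells. A \emph{cover} of a family of pairs of cells assigns weights $z_{A,B}\ge0$ to the subproblems, so that each pair in the family belongs to subproblems of total weight at least $1$. The cover is \emph{cheap} if
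\[
\sum z_{A,B}\,\varphi\bigl(|A|/|P|,\,|B|/|Q|\bigr)\le 1/2 .
\]
A pair of cells is \emph{live} if $M(\sigma,\tau)>\Delta(P,Q)^2$. Section~\ref{sec:analysis} proves the following.

\begin{lemma}[Covering lemma]\label{lem:cover}
There is an $r=r(\eps)$ such that, for all $P,Q\subset\R^4$ with at least $r$ points each and all $r$-partitions of them, the live pairs have a cheap cover.
\end{lemma}

Fix this $r$. The procedure \texttt{Refine}$(P,Q)$ returns a number $\theta$ and $O(1)$ weighted subproblems. If one of the sets has fewer than $r$ points, it computes $\theta=\Delta(P,Q)^2$ by brute force and returns no subproblems. Otherwise it computes $r$-partitions. Among the numbers $0$ and $M(\sigma,\tau)$, it finds the smallest $\theta$ for which the pairs with $M(\sigma,\tau)>\theta$ have a cheap cover. It returns $\theta$ and that cover.

Finding $\theta$ requires $O(1)$ comparisons of algebraic numbers and $O(1)$ linear programs of constant size. Thus \texttt{Refine} takes $O(|P|+|Q|)$ time. Its output satisfies:
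\begin{enumerate}
\item[(a)] $\theta\le\Delta(P,Q)^2$, by Lemma~\ref{lem:cover};
\item[(b)] every pair with $|p-q|^2>\theta$ lies in subproblems of total weight at least $1$;
\item[(c)] $\sum z_{A,B}\,\varphi(|A|,|B|)\le\varphi(|P|,|Q|)/2$.
\end{enumerate}

\begin{lemma}\label{lem:time}
Given Lemma~\ref{lem:cover}, one can compute $\Delta(P,Q)$ deterministically in $O(\varphi(|P|,|Q|))$ time.
\end{lemma}

\begin{proof}
We first get rid of the weights. Apply \texttt{Refine} recursively to a constant depth $j$. Give each subproblem at depth $j$ the product of the weights along its path, and let $\theta$ be the largest number returned by any call. Then (a) and (b) still hold, and (c) holds with $2^{-j}$ in place of $1/2$.

The calls use $2^{O(j)}$ polynomials of degree at most $r$. These have $2^{O(j)}$ cells in $\R^4$ \cite{BPR06}, and the cell of a point determines which subproblems contain it. Consider the pairs of these cells that lie in subproblems of total weight at least $1$. The integrality gap of weighted set cover is logarithmic in the number of elements \cite{Chv79}. Hence all these pairs can be covered by an unweighted collection of subproblems with
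\[
\sum\varphi(|A|,|B|)\le O(j)\,2^{-j}\varphi(|P|,|Q|)\le\varphi(|P|,|Q|)/2,
\]
if $j$ is a large enough constant.

Find such a collection by exhaustive search, and solve its members recursively. By (a) and (b), $\Delta(P,Q)^2$ is the maximum of $\theta$ and the values $\Delta(A,B)^2$. The work outside the recursive calls is $O(|P|+|Q|)=O(\varphi(|P|,|Q|))$, so the total is bounded by a geometric series.
\end{proof}

\section{Theoretical Analysis}\label{sec:analysis}

Suppose that Lemma~\ref{lem:cover} is false. Then for every $r$ there is an instance $P,Q$, with $r$-partitions, whose live pairs have no cheap cover. We suppress the index $r$. A \emph{constant} is independent of $r$, and $o(1)$ refers to $r\to\infty$.

Scale and translate each instance so that $\Delta(P,Q)=1$ and $0\in P$. Then $S\ge0$ on $P\times Q$, and all lifted points lie in $[-4,4]^5$. Let $\mu$ and $\nu$ be the uniform distributions on $P$ and $Q$.

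The proof has four steps:
\begin{enumerate}
\item[(i)] Duality gives a well spread distribution $\lambda$ on the live pairs (Section~\ref{ss:lambda}).
\item[(ii)] This distribution cannot put much mass on a configuration that we call a chain (Section~\ref{ss:nochain}).
\item[(iii)] In a limit of the instances, the partners of a point are in convex position in a strong sense (Section~\ref{ss:limit}).
\item[(iv)] Such partners always yield a chain (Section~\ref{ss:chain}).
\end{enumerate}

\subsection{A distribution on the live pairs}\label{ss:lambda}

\begin{lemma}\label{lem:lambda}
There is a probability distribution $\lambda$ on $P\times Q$ with the following properties.
\begin{enumerate}
\item[(a)] For all $A\subseteq P$ and $B\subseteq Q$, we have $\lambda(A\times B)\le2\varphi(\mu(A),\nu(B))$. In particular, $\lambda(A\times Q)\le4\mu(A)^\eps$ and $\lambda(P\times B)\le4\nu(B)^\eps$.
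\item[(b)] If $X,Y\subseteq\R^4$ have constant complexity and $S\ge0$ on $X\times Y$, then $\lambda(X\times Y)=o(1)$, uniformly in $X$ and $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By linear programming duality, there are weights on the live pairs, of total more than $1/2$, such that each subproblem $(A,B)$ contains weight at most $\varphi(\mu(A),\nu(B))$. Normalize them, and spread the weight of each live pair uniformly over its pairs of input points. This gives (a) for subproblems.

For an arbitrary $A$, form a random union of cells $A'$, taking each cell with probability equal to the fraction of its input points that lie in $A$. Form $B'$ from $B$ independently. Then $\lambda(A\times B)=\mathbb E\,\lambda(A'\times B')$, and (a) follows because $\varphi$ is concave in each argument.

For (b), let the complexity be $b\le r$. No live pair is contained in $X\times Y$. So if $(p,q)\in X\times Y$ belongs to a live pair, then the cell of $p$ or of $q$ is crossed by a polynomial defining $X$ or $Y$, respectively. By (a), this has probability at most $8(b/r)^\eps$.
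\end{proof}

We write $\lambda_q$ for the conditional distribution of $p$ given $q$, and $\lambda_p$ for that of $q$ given $p$.

\begin{lemma}\label{lem:spread}
Let $\lambda'\le\Gamma\lambda$ be a probability distribution. Let $A_1,A_2,\dots\subseteq P$ be disjoint, with $\mu(A_i)\le1/N$. For $(p,q)\sim\lambda'$, the probability that $p$ lies in some $A_i$ with $\lambda'_q(A_i)>N^{-\eps/2}$ is at most $4\Gamma N^{-\eps/2}$. The same holds with $P$ and $Q$ exchanged.
\end{lemma}

\begin{proof}
Let $B_i=\{q:\lambda'_q(A_i)>N^{-\eps/2}\}$, so that $\sum\nu(B_i)\le N^{\eps/2}$. Then $\sum\mu(A_i)^\eps\nu(B_i)\le N^{-\eps/2}$. By Jensen's inequality,
\[
\sum\mu(A_i)\nu(B_i)^\eps\le\Bigl(\sum\mu(A_i)\nu(B_i)\Bigr)^\eps\le N^{-\eps/2}.
\]
Now apply Lemma~\ref{lem:lambda}(a) to each $A_i\times B_i$.
\end{proof}

\subsection{There are no heavy chains}\label{ss:nochain}

Two random variables are \emph{$\rho$-independent} if their joint law is within $\ell_1$-distance $\rho$ of the product of their laws.

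\begin{lemma}\label{lem:entropy}
For all $\delta,\rho\in(0,1)$ there are $R$ and $m_0$ with the following property. Let $(p,q)$ be a random pair with finite range. Let $a=a(p)\in[R]^m$ and $b=b(q)\in[R]^{m'}$ be strings, with $m,m'\ge m_0$. Suppose that each of the events
\[
\Pr[a\mid q]\le R^{-\delta m},\qquad \Pr[b\mid p]\le R^{-\delta m'}
\]
has probability at least $0.9$. Then there are positions $k,l$ and an event, of probability at least some $c(\delta,\rho,m,m')>0$, conditioned on which:
\begin{enumerate}
\item[(a)] the prefixes $a_{<k}$ and $b_{<l}$ are fixed;
\item[(b)] $p$ and $b_l$ are $\rho$-independent, and so are $q$ and $a_k$;
\item[(c)] each value of $a_k$, and each value of $b_l$, has probability at most $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $g=\delta^2/16$, $\kappa=\rho g/6$ and $\eta=\kappa g/16$. Choose $R$ with $R^{\delta/2}\ge20/\kappa$. Call the digit $a_k$ \emph{light} if $\Pr[a_k\mid q,a_{<k}]\le\kappa$, and call $b_l$ light if $\Pr[b_l\mid p,b_{<l}]\le\kappa$.

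For fixed $q$, at most $2^m\kappa^{-m}R^{\delta m/2}\le0.1R^{\delta m}$ strings have fewer than $\delta m/2$ light digits. So $a$ has at least $\delta m/2$ light digits with probability at least $0.8$, and likewise for $b$. Choose $k$ and $l$ uniformly and independently. Then $a_k$ and $b_l$ are both light with probability at least $0.6\,\delta^2/4\ge2g$.

Partition the distributions on $[R]$ into a finite number $J$ of classes of $\ell_1$-diameter at most $\eta$, so that the set of entries that are at most $\kappa$ is the same throughout a class. Choose a representative of each class. Let $U_l$ be the representative of $\law(b_l\mid p,b_{<l})$, and $V_k$ that of $\law(a_k\mid q,a_{<k})$. Put
\[
Z=(k,l,a_{<k},b_{<l},U_l,V_k).
\]
Conditioning on $(p,Z)$ is the same as conditioning on $(p,k,l,b_{<l},V_k)$. For every fixed $k$, the chain rule for mutual information gives
\[
\sum_l I(b_l;V_k\mid p,b_{<l})=I(b;V_k\mid p)\le\ln J .
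\]
Take $m_0\ge2\ln J/\eta^2$. By Pinsker's inequality, $\mathbb E\,\|\law(b_l\mid p,Z)-U_l\|_1\le2\eta$. Symmetrically, $\mathbb E\,\|\law(a_k\mid q,Z)-V_k\|_1\le2\eta$.

Let $e(Z)$ be the conditional expectation, given $Z$, of the sum of these two distances. Then $\Pr[e(Z)>\kappa]\le g/4$. With probability at least $g$, the value of $Z$ is such that both digits are light with conditional probability at least $g$. The number of values of $Z$ is bounded in terms of $\delta,\rho,m,m'$. So some value $z$ has this last property, has $e(z)\le\kappa$, and has probability bounded from below.

Given $Z=z$, the law of $(p,b_l)$ is within $\kappa$ of the product of $\law(p\mid z)$ and $U_l$. Condition further on both digits being light. Given $z$, this is the intersection of a condition on $p$ and a condition on $b_l$, and it has probability at least $g$. The law of $(p,b_l)$ is now within $2\kappa/g$ of a product law, and hence within $6\kappa/g=\rho$ of the product of its marginals. Each value of $b_l$ has probability at most $2\kappa/g\le\rho$. The same argument applies to $(q,a_k)$.
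\end{proof}

Let $C_0$ be an absolute constant, determined by the construction in Lemma~\ref{lem:chain}. A \emph{chain} of length $N$ consists of disjoint sets $O_1,\dots,O_N\subset\R^4$, a set $O\subset\R^4$, and continuous functions $t:O\to\R$ and $w:O\to(0,\infty)$. Each of them has complexity at most $C_0$, and the sets $\{y\in O:w(y)\ge\theta\}$ are compact for $\theta>0$. We require:
\begin{quote}
$(*)$ If $y,y'\in O$ and $t(y)=t(y')$, then the function
\[
x\mapsto S(x,y)/w(y)-S(x,y')/w(y')
\]
has at most $C_0$ breaks.
\end{quote}
Here a \emph{break} is an index $i$ such that the function takes both a negative and a nonnegative value on $O_i\cup O_{i+1}$.

The chain is \emph{$c$-heavy} if, with probability at least $c$ under $\lambda$, we have $q\in O$ and $\lambda_q(O_i)\ge c$ for all $i$.

\begin{lemma}\label{lem:nochain}
There is an $N=N(\eps)$ such that, for every $c>0$ and all sufficiently large $r$, there is no $c$-heavy chain of length $N$.
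\end{lemma}

\begin{proof}
Let $\rho$ be a small absolute constant. Take $R$ and $m_0$ from Lemma~\ref{lem:entropy} with $\delta=\eps/3$, and let $N=R^{m_0}$. Suppose there is a $c$-heavy chain. Deleting the part of $O$ where $w$ is smaller than all its values on $Q\cap O$, we may assume that $O$ is compact.

\emph{Bands.} Define a distribution $\lambda'$ as follows. Draw $q$ conditioned on the event in the definition of heaviness, draw $i\in[N]$ uniformly, and draw $p$ from $\lambda_q$ conditioned on $O_i$. Then $\lambda'\le\lambda/c^2$. Let $a(p)$ be the base-$R$ expansion of $i-1$. It is uniform given $q$.

Sort $Q\cap O$ by $t$, breaking ties arbitrarily, and cut it into $R^{m'}$ runs of nearly equal size. Let $b(q)$ be the base-$R$ expansion of the index of the run of $q$. For large $r$, each run has $\nu$-measure at most $2R^{-m'}$. By Lemma~\ref{lem:spread}, the hypothesis of Lemma~\ref{lem:entropy} holds if $m'$ is a large constant.

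Let $\lambda^*$ be the conditional distribution given by that lemma, and let $\mu^*,\nu^*$ be its marginals. It is at most a constant multiple of $\lambda$. Write $\alpha=a_k$ and $\beta=b_l$. Since the prefixes are fixed, each value of $\alpha$ corresponds to a union $O(\alpha)$ of consecutive sets $O_i$. Each value of $\beta$ corresponds to consecutive points of $Q\cap O$. Let $I(\beta)$ be the intersection of $t(O)$ with the smallest interval containing their $t$-values. These intervals have disjoint interiors.

\emph{A reference curve.} Apply Lemma~\ref{lem:density} to $\mu^*$ and $\nu^*$ to get $\sigma$ and the closed set $T$. Let $\bar\xi\in\R^5$ be a centerpoint of the lift of $\mu^*$ restricted to $\sigma$. Thus every closed halfspace containing $\bar\xi$ has at least $1/6$ of this mass.

For $u\in t(O)$, let $y(u)$ minimize $S(\bar\xi,y)/w(y)$ over the points $y\in T\cap O$ with $t(y)=u$. If there are no such points, let $y(u)$ be a point of $O$ with $t(y)=u$. In both cases take the lexicographically smallest choice. The complexity of $y(\cdot)$ is then bounded by an absolute constant. For $x\in\R^4$ and $y\in O$, define
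\[
F_x(u)=\frac{S(x,y(u))}{w(y(u))},\qquad G_y(x)=\frac{S(x,y)}{w(y)}-F_x(t(y)),
\]
so that
\begin{equation}\label{eq:sum}
S(x,y)/w(y)=F_x(t(y))+G_y(x).
\end{equation}
If $p\in\sigma$ and $q\in T\cap O$, then $F_p(t(q))\ge0$. Also, $G_q$ is an affine function of the lift, and it is nonnegative at $\bar\xi$. So it is nonnegative on at least $1/6$ of the mass of $\sigma$. Hence, for \emph{independent} $p\sim\mu^*$ and $q\sim\nu^*$,
\begin{equation}\label{eq:low}
\Pr[\,F_p(t(q))\ge0\text{ and }G_q(p)\ge0\,]\ge c_0/6 .
\end{equation}

\emph{Signs.} Call $x$ \emph{plus} on $\beta$ if $F_x\ge0$ throughout $I(\beta)$, \emph{minus} if $F_x<0$ throughout $I(\beta)$, and \emph{mixed} otherwise. Classify $y$ on $\alpha$ in the same way, using $G_y$ on $O(\alpha)$.

There is an absolute constant $C$ such that each point is mixed on at most $C$ values. For $F_x$ this follows from its bounded complexity, and for $G_y$ from $(*)$. So the probability that $p$ is mixed on $\beta(q)$ is at most $C\rho$ for an independent pair. By $\rho$-independence it is at most $(C+1)\rho$ under $\lambda^*$. The same bounds hold for $q$ on $\alpha(p)$.

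Fix $(\alpha,\beta)$. Consider the points $x\in O(\alpha)$ that are plus on $\beta$, and the points $y$ with $t(y)\in I(\beta)$ that are plus on $\alpha$. These two sets have constant complexity, and $S\ge0$ on their product by \eqref{eq:sum}. By Lemma~\ref{lem:lambda}(b), the $\lambda^*$-probability that both $p$ and $q$ are plus is $o(1)$.

Let $\mathcal S$ be the set of pairs $(\alpha,\beta)$ such that no point of $P\cap O(\alpha)$ is minus on $\beta$. If $(\alpha,\beta)\notin\mathcal S$, then no point of $Q$ with digit $\beta$ is minus on $\alpha$, since \eqref{eq:sum} would give an input pair with $S<0$. Therefore, under $\lambda^*$, each of the events
\[
\{(\alpha,\beta)\in\mathcal S,\ q\text{ is plus on }\alpha\},\qquad
\{(\alpha,\beta)\notin\mathcal S,\ p\text{ is plus on }\beta\}
\]
has probability at most $(C+1)\rho+o(1)$.

The first event depends only on $(q,\alpha)$, and the second only on $(p,\beta)$. So for an independent pair each has probability at most $(C+2)\rho+o(1)$. The event in \eqref{eq:low} implies that one of these two events occurs, or that one of the points is mixed. Thus $c_0/6\le(4C+4)\rho+o(1)$, which is false for small $\rho$ and large $r$.
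\end{proof}

\subsection{The partners of a point are in convex position}\label{ss:limit}

We now pass to a limit. Fix a nonprincipal ultrafilter on the indices $r$, and let $K$ be the corresponding ultrapower of $\R$. It is a real closed field. A sequence of points, one from each instance, is a point of $K^4$. A first-order statement holds in $K$ exactly when it holds for a set of indices in the ultrafilter.

A finite random experiment defined for every $r$ has a limit. A sequence of events is assigned the ultralimit of its probabilities, and this extends to a countably additive probability measure \cite{Loe75}. Below, ``almost surely'' and ``with positive probability'' refer to this measure.

Let $K_0\subset K$ be a \emph{countable} real closed subfield that contains:
\begin{itemize}
\item for each integer $j$, the coefficients of the functions that Lemma~\ref{lem:part} gives for the lift of $P$;
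\item for each integer $N$ and each function $F:K^4\to K$ that is semialgebraic over $K_0$, the $N$-quantiles of $F$ on $P$ and on $Q$.
\end{itemize}
The quantiles are finitely many values such that each open interval they delimit contains $F(p)$ for at most a $1/N$ fraction of the points. Such a field is obtained as the union of a countable increasing sequence of fields.

A \emph{walk} $v_0,v_1,\dots$ starts from one of the marginals of $\lambda$ and draws $v_{i+1}$ from $\lambda_{v_i}$. It is stationary and reversible. Call $v,v'\in K^4$ \emph{separated} if, for all functions $F,G$ that are semialgebraic over $K_0$, the closed interval between $F(v)$ and $G(v')$ contains an element of $K_0$.

\begin{lemma}\label{lem:sep}
For every $L\ge1$, the points $v_0$ and $v_L$ of a walk are almost surely separated.
\end{lemma}

\begin{proof}
There are countably many pairs $F,G$, so fix one. If the condition fails, then $F(v_0)$ and $G(v_L)$ lie in the same open interval delimited by the $N$-quantiles of $G$. This interval is determined by $v_0$. By Lemma~\ref{lem:spread}, the probability that $G(v_L)$ falls in an interval whose conditional probability given $v_{L-1}$ exceeds $N^{-\eps/2}$ is at most $4N^{-\eps/2}$. So the failure probability is at most $5N^{-\eps/2}$, for every $N$.
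\end{proof}

Call $(p,q)$ \emph{certified} if the lift of $q$ lies in a convex polytope $\Pi\subset K^5$, with vertices in $K_0^5$, on which $S(p,\cdot)\ge0$. There are countably many such polytopes. So by Lemma~\ref{lem:lambda}(b), a pair drawn from $\lambda$ is almost surely not certified. The ends of a long walk behave in the opposite way.

\begin{lemma}\label{lem:walk}
Let $L$ be odd, with $(1-\eps)^{-L}>50$. For a walk starting in $P$, the pair $(v_0,v_L)$ is almost surely certified.
\end{lemma}

\begin{proof}
We estimate probabilities in the finite instances. Fix $\theta>0$. Call a point \emph{thin} if its probability under the marginal of $\lambda$ is less than $\theta$ times its probability under $\mu$ or $\nu$. The walk visits a thin point with probability at most $(L+1)\theta$.

Given $B_0\subseteq Q$, let $B_{i+1}$ be the set of points $v$ on the other side from $B_i$ that are not thin and have $\lambda_v(B_i)>\theta$. Let $b_i$ be the measure of $B_i$ under $\mu$ or $\nu$. Lemma~\ref{lem:lambda}(a) gives
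\[
\theta^2b_{i+1}\le2b_{i+1}b_i^\eps+2b_{i+1}^\eps b_i .
\]
If $4b_i^\eps\le\theta^2$, it follows that $b_{i+1}\le(4b_i/\theta^2)^{1/(1-\eps)}$. Hence, if $b_0\le j^{-1/10}$, then $j^5b_L\to0$ as $j\to\infty$, uniformly in $r$ and $B_0$.

Suppose the walk starts outside $B_L$, avoids thin points, and ends in $B_0$. Then at some step it moves into $B_i$ from a point outside $B_{i+1}$ that is not thin. Given the starting point, this has probability at most $L\theta$.

Now take the $O(j^5)$ cells that Lemma~\ref{lem:part} gives for the lift of $P$. For a cell $\sigma$ that meets $P$, let $B_0(\sigma)$ be the set of $q\in Q$ for which $S(\cdot,q)$ crosses $\sigma$. If $p\in\sigma$ and $q\notin B_0(\sigma)$, then $S(\cdot,q)\ge0$ on $\sigma$. In the limit, such a pair is certified by
\[
\Pi=\{\zeta\in[-4,4]^5: S(\xi,\zeta)\ge0\text{ for all vertices }\xi\text{ of the closure of }\sigma\}.
\]
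We have $\sum_\sigma\mu(\sigma)\nu(B_0(\sigma))=O(j^{-1/5})$. So the cells with $\nu(B_0(\sigma))>j^{-1/10}$ have total measure $O(j^{-1/10})$. For the other cells, the union of the sets $B_L(\sigma)$ has measure tending to $0$ as $j\to\infty$. By Lemma~\ref{lem:lambda}(a), the probability that $v_0$ lies in one of these two exceptional sets also tends to $0$. Thus $(v_0,v_L)$ fails to be certified with probability at most $(2L+1)\theta$, and $\theta$ was arbitrary.
\end{proof}

A \emph{quadratic} is a function of the form $f(x)=f_0+\ip{\vec f}{x}+f_5|x|^2$, that is, an affine function of the lift.

\begin{lemma}\label{lem:convex}
Fix $n\ge2$. Draw $q$ from the marginal of $\lambda$, and draw $p_1,\dots,p_n$ independently from $\lambda_q$. With positive probability, the points $p_i$ are pairwise separated, and there are quadratics $c_1,\dots,c_n$ over $K_0$, each with coefficient $-1$ on $|x|^2$, such that
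\begin{equation}\label{eq:sepa}
c_j(p_j)<0,\qquad c_j(p_i)\ge0\ \ (i\ne j),\qquad c_j(q)\le1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $L$ be the largest odd integer for which $(v_0,v_L)$ is uncertified with positive probability $\pi$. It exists, since $L=1$ qualifies and large $L$ do not.

From each $p_j$, run an independent walk of length $L$, ending at $q_j$. These $n$ experiments are independent and identically distributed given $q$. By Jensen's inequality, all the pairs $(p_j,q_j)$ are uncertified with probability at least $\pi^n$. (Apply the inequality to finitely many polytopes at a time, and take the limit.)

For $i\ne j$, the path $p_i,q,p_j,\dots,q_j$ is a walk of length $L+2$. So $(p_i,q_j)$ is almost surely certified. By Lemma~\ref{lem:sep}, the $p_i$ are almost surely pairwise separated, and $q$ is almost surely separated from each $q_j$. Assume that all these events hold.

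Fix $j$, and choose $z\in K_0^4$ that lies between $q$ and $q_j$ in every coordinate. Let $\Pi$ be the intersection of the polytopes certifying $(p_i,q_j)$, for $i\ne j$, with the halfspaces
\[
S(z,\zeta)\le1,\qquad \operatorname{sign}(q^{(k)}-z^{(k)})\cdot(\zeta_k-z^{(k)})\le0\quad(k\le4),
\]
where superscripts denote coordinates. This polytope is defined over $K_0$ and contains the lift of $q_j$. Since $(p_j,q_j)$ is not certified, some vertex $\zeta$ of $\Pi$ has $S(p_j,\zeta)<0$. Put $c_j=S(\cdot,\zeta)$. The first two conditions of \eqref{eq:sepa} are clear, and
\[
c_j(q)=S(z,\zeta)-|q-z|^2+2\sum_{k\le4}(q^{(k)}-z^{(k)})(\zeta_k-z^{(k)})\le1 .\qedhere
\]
\end{proof}

\subsection{Constructing a chain}\label{ss:chain}

Put $\eta=10^{-10}$. A sequence of positive numbers \emph{drifts} if it increases by a factor of at least $1+\eta$ at every step, or decreases by such a factor at every step. Two functions \emph{drift apart} along a sequence of points if each has a constant nonzero sign on the sequence, and the absolute value of their ratio drifts.

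\begin{lemma}\label{lem:drift}
For every $N$ there is an $n$ with the following property. Let $q,p_1,\dots,p_n$ be as in the conclusion of Lemma~\ref{lem:convex}. After moving the origin to a point of $K_0^4$, and permuting and reflecting the coordinates, there are a sequence of $N$ of the points $p_i$ and a quadratic $h$ over $K_0$ such that:
\begin{itemize}
\item the points of the sequence satisfy $0<|x|\le\eta$ and $x_1\ge|x|/2$;
\item any two of the functions $1,\ x_1,\ |x|^2,\ h$ drift apart along it, with one possible exception.
\end{itemize}
The exception is the pair $|x|^2,h$. It can occur only if $h$ is one of the $c_j$ and is positive on the sequence.
\end{lemma}

\begin{proof}
\emph{Choosing the origin.} The points are distinct by \eqref{eq:sepa}, and their diameter is at most $2$. Given a set of diameter $d$, cover it by $O(1)$ sets of diameter at most $\eta d/9$, and keep the most populous one. Select a point at distance at least $d/3$ from the kept set, and repeat inside that set. This selects a sequence that is as long as we wish, if $n$ is large.

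By separation, some point of $K_0^4$ lies between the last two selected points in every coordinate. Make it the origin. Drop the first point and the last two, and renumber. Then $0<|p_i|\le\eta$ and $|p_{i+1}|\le\eta|p_i|$. By pigeonholing, we may assume that the first coordinate $s_i$ of $p_i$ is at least $|p_i|/2$. Thus $s_{i+1}\le2\eta s_i$, and the functions $1,x_1,|x|^2$ drift apart along every subsequence.

\emph{A homogeneous subsequence.} By Ramsey's theorem we may pass to a subsequence, again written $p_1,\dots,p_n$, now with $n=2N+30$, on which the answer to each of the following questions does not depend on the indices.
\begin{enumerate}
\item For $l<j$: is $c_j(p_l)=0$?
\item For $l<l'<j$, and for each of the quantities $c_j(p_l)$ and $c_j(p_l)/s_l$: when $l$ is replaced by $l'$, does it grow by a factor of at least $1+\eta$, shrink by such a factor, or neither?
\item For $j<m<m'$: what is the sign of $c_j(p_{m'})-c_j(p_m)$?
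\item For $j<m<m'<m''$: is $|c_j(p_{m'})-c_j(p_{m''})|>|c_j(p_m)-c_j(p_{m'})|$?
\item For $j<m<m'<m''$: is $|c_j(p_{m'})-c_j(p_{m''})|/s_{m'}>4\,|c_j(p_m)-c_j(p_{m''})|/s_m$?
\end{enumerate}
Suppose that no suitable $h$ exists. Fix $j$ with $N<j\le N+27$. For a quadratic $f$ and $m<n$, write
\[
f[m]=\bigl(f(p_m)-f(p_n)\bigr)/s_m .
\]

\emph{The points before $p_j$.} If $c_j(p_l)$ and $c_j(p_l)/s_l$ are positive and both drift for $l<j$, then $h=c_j$ is suitable. So one of the following holds for all $l<j$:
\begin{align*}
\text{(A)}\quad&\theta_j\le c_j(p_l)\le(1+\eta)\theta_j,&&\text{for some }\theta_j>0;\\
\text{(B)}\quad&\theta_j\le c_j(p_l)/s_l\le(1+\eta)\theta_j,&&\text{for some }\theta_j\ge0 .
\end{align*}

\emph{The points after $p_j$.} The values $\tau_m=c_j(p_m)$, for $m>j$, are monotone.

Suppose the answer to question 4 is yes. By separation, choose $a\in K_0$ between $\tau_{j+1}$ and $\tau_{j+2}$, and put $h=c_j-a$. For $m\ge j+3$, the value $h(p_m)$ has constant sign and at least doubles in size at each step. So $h$ is suitable.

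Suppose the answer to question 4 is no and the answer to question 5 is yes. Choose $a\in K_0$ between $\tau_{n-1}$ and $\tau_n$, and put $h=c_j-a$. For $j<m\le n-2$, the value $h(p_m)$ has constant sign and at least halves in size at each step. Its size is between $|\tau_m-\tau_n|/2$ and $|\tau_m-\tau_n|$. Hence $|h|/x_1$ at least doubles at each step, and so does $|h|/|x|^2$. Again $h$ is suitable.

So the answer to question 5 is no, which gives
\begin{equation}\label{eq:later}
|c_j[m]|\le4\,|c_j[j+1]|\qquad(j<m<n).
\end{equation}

\emph{A contradiction by rank.} Put $f_j=c_j$ in case (A), and $f_j=c_j-\theta_jx_1$ in case (B). Let $M_j$ be the maximum of $|f_j[m]|$ over $m\in\{j-1,j,j+1\}$. We claim that $M_j>0$ and
\begin{equation}\label{eq:tri}
|f_j[l]|\le8\eta M_j\ \ (l<j-1),\qquad |f_j[m]|\le14M_j\ \ (j<m<n).
\end{equation}
Write $\tau=c_j(p_n)\ge0$, and recall that $c_j(p_j)<0$.

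In case (A), we have
\[
M_j\ge\max\Bigl(\frac{\theta_j-\tau}{s_{j-1}},\frac{\tau}{s_j}\Bigr)\ge\frac{\max(\theta_j,\tau)}{2s_{j-1}},
\]
while $|f_j[l]|\le2\max(\theta_j,\tau)/s_l$. This gives the first bound, and \eqref{eq:later} gives the second.

In case (B), note that $1-2\eta\le x_1[m]\le1$ for all $m<n$. Hence $M_j\ge-f_j[j]>\tau/s_j+\theta_j/2$. For $l<j$ we get $|f_j[l]|\le\max(3\eta\theta_j,\,2\eta\tau/s_j)\le6\eta M_j$. For $m>j$, inequality \eqref{eq:later} gives $|f_j[m]|\le4(M_j+\theta_j)+\theta_j\le14M_j$. This proves the claim.

Take six values $j_1<\dots<j_6$ of $j$, spaced three apart, and let $m_k$ attain $M_{j_k}$. Consider the $6\times6$ matrix with entries $f_{j_k}[m_l]/M_{j_k}$. Its diagonal entries are $\pm1$. By \eqref{eq:tri}, the entries below the diagonal have size at most $8\eta$, and those above it at most $14$. So its determinant has size at least $1-6!\cdot8\eta\cdot14^5>0$. But $f[m]$ is linear in $f$ and vanishes on constants, and the quadratics modulo constants form a space of dimension $5$. This is a contradiction.
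\end{proof}

The next lemma uses that the dimension is four. It also uses the condition $c_j(q)\le1$, which reflects that we are maximizing distances and not minimizing them.

\begin{lemma}\label{lem:chain}
Let $N$ be larger than a suitable absolute constant. In the situation of Lemma~\ref{lem:drift}, there is a chain of length $N$, defined over $K_0$, such that $q\in O$ and $O_i$ contains the $i$th point of the sequence.
\end{lemma}

\begin{proof}
\emph{The sets $O_i$.} Write $p_1,\dots,p_N$ for the sequence. Let $F$ be the absolute ratio of two functions that drift apart, oriented so that it increases. By separation there are $a_i\in K_0$ with $(1+\eta)F(p_i)\le a_i\le F(p_{i+1})$.

Define $O_i$ by the conditions $a_{i-1}\le F\le a_i/(1+\eta)$ for each such ratio, omitting the bounds that are undefined at the two ends. Add the conditions that $0<|x|\le\eta$, that $x_1\ge|x|/2$, and that $h$ has the same sign as on the sequence. The sets $O_i$ are disjoint and have bounded complexity, and the ratios drift along any choice of points $x^i\in O_i$.

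\emph{Combinations with few breaks.} Consider
\[
g=\gamma_0+\gamma_1x_1+\gamma_2|x|^2+\gamma_3h .
\]
Each of its four terms has a constant sign on $\bigcup O_i$. Call an index $i$ \emph{good} if, for every two nonzero terms that drift apart, the same one of them is more than four times larger in size than the other throughout $O_i\cup O_{i+1}$. All but $O(1)$ indices are good.

Suppose that we are not in the exceptional case of Lemma~\ref{lem:drift}, or that $\gamma_2\gamma_3\ge0$. Then any two terms of opposite signs drift apart. At a good index, the largest term therefore determines the sign of $g$, and this sign is the same throughout $O_i\cup O_{i+1}$. So $g$ has $O(1)$ breaks, and it is not identically zero unless all its coefficients vanish.

It follows that $1,x_1,|x|^2,h$ are linearly independent. Indeed, in the exceptional case $h$ has coefficient $-1$ on $|x|^2$, so a dependence would have $\gamma_2=\gamma_3$. Thus the span of these four functions is the set of quadratics $f$ whose linear part $\vec f$ lies in a certain two-dimensional subspace $E$.

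\emph{The set $O$ and the functions $t,w$.} Start with the ball $|y|\le2$. In the exceptional case, intersect it with $\{h\le1\}$. The resulting set contains $q$.

If $q\in E$, let $O$ be the part of this set in $E$, and put $w=1$ and $t=0$. Otherwise, choose linear forms $\psi_1,\psi_2$ over $K_0$ with common kernel $E$ and $\psi_1(q)>0$. Two forms suffice because the dimension is four. Let $O$ be the part of the set where $\psi_1>0$, and put $w=\psi_1$ and $t=\psi_2/\psi_1$.

\emph{Verifying $(*)$.} Let $y,y'\in O$ with $t(y)=t(y')$. Put $u=1/w(y)$, $u'=1/w(y')$ and
\[
g=uS(\cdot,y)-u'S(\cdot,y').
\]
The linear part of $g$ is $2(uy-u'y')\in E$, so $g$ is a combination as above. Only the exceptional case with $\gamma_2\gamma_3<0$ remains.

For a quadratic $f$, let $\Lambda_y(f)=f(y)+f_5$. This is the mean of $f$ over the unit sphere around $y$. We have $\Lambda_y(S(\cdot,y'))=-|y-y'|^2$. Hence the average $\Lambda=(u\Lambda_y+u'\Lambda_{y'})/(u+u')$ satisfies $\Lambda(g)=0$. Moreover,
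\[
\Lambda(1)=1,\qquad|\Lambda(x_1)|\le2,\qquad\Lambda(|x|^2)\ge1,\qquad\Lambda(h)\le0,
\]
the last because $h_5=-1$ and $h\le1$ on $O$. Since $\gamma_2\gamma_3<0$, the numbers $\gamma_2\Lambda(|x|^2)$ and $\gamma_3\Lambda(h)$ do not have opposite signs. So $\Lambda(g)=0$ gives $|\gamma_2|\le|\gamma_0|+2|\gamma_1|$. On $\bigcup O_i$ this implies
\[
|\gamma_2|\,|x|^2\le\tfrac14\max(|\gamma_0|,\,|\gamma_1|x_1).
\]
The other three terms drift apart pairwise. At a good index, the largest of them therefore outweighs all the remaining terms together, and determines the sign of $g$. So $g$ has $O(1)$ breaks in this case too.

All complexities and break counts here are bounded by an absolute constant, which we take as $C_0$.
\end{proof}

\subsection{The result}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Suppose the lemma fails. Take $N$ from Lemma~\ref{lem:nochain}. It can be made as large as Lemma~\ref{lem:chain} requires by increasing $m_0$. Take $n$ from Lemma~\ref{lem:drift}.

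By Lemmas~\ref{lem:convex}, \ref{lem:drift} and \ref{lem:chain}, with positive probability there are a chain over $K_0$ and distinct indices $j_1,\dots,j_N$ such that $q\in O$ and $p_{j_i}\in O_i$ for all $i$. There are only countably many chains over $K_0$. So one chain and one choice of indices occur with positive probability, say more than $2c$.

Being a chain is a first-order property of the defining coefficients. Hence for infinitely many $r$ there is a chain in $\R^4$ with
\[
\mathbb E\Bigl[\mathbf 1_{q\in O}\prod_{i=1}^N\lambda_q(O_i)\Bigr]\ge2c .
\]
The quantity inside the expectation lies in $[0,1]$, so it is at least $c$ with probability at least $c$. The chain is therefore $c$-heavy, contradicting Lemma~\ref{lem:nochain}.
\end{proof}

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, a diametrical pair of $n$ points in $\R^4$ can be computed deterministically in $O(n^{1+\eps})$ time on the real RAM. The same holds for a furthest pair between two sets of at most $n$ points each.
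\end{theorem}

\begin{proof}
Lemmas~\ref{lem:cover} and \ref{lem:time} give the distance $\Delta(P,Q)$. To find a pair attaining it, halve both sets, evaluate the four combinations of halves, and continue with the best one. The costs decrease geometrically.
\end{proof}

\section{Conclusions}\label{sec:concl}

We showed that the exact diameter in $\R^4$ can be computed in near-linear time. The result does not extend to $\R^5$ unless Hopcroft's problem can also be solved in near-linear time, by a reduction in the style of Erickson \cite{Eri95}.

To see this, take a point $(a,b)$ and a line with slope $c$ and intercept $d$. Put $x=(a^2,a,ab,b)$ and $y=(c^2/2,\,cd,\,-c,\,-d)$. For a large $L$, map the point and the line to
\[
p=\Bigl(x,\ \frac{|x|^2+b^2}{2L}\Bigr),\qquad q=\Bigl(y,\ L-\frac{|y|^2+d^2}{2L}\Bigr).
\]
Then $|p-q|^2=L^2-(ca+d-b)^2+O(L^{-2})$. If $L$ is treated as a symbolic, arbitrarily large number, a diametrical pair reveals an incidence whenever there is one.

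Unlike the algorithm of \cite{HP01}, ours is not practical. The constant $r(\eps)$ comes from a compactness argument, and we have no explicit bound on it. We leave open whether the factor $n^\eps$ can be replaced by a polylogarithmic one, and whether a simple rule for grouping the pairs of cells achieves near-linear time.

\end{document}
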